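# Convergence of Entropy-Stable High-Order Schemes through Strong Shocks in Gas Dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** High-order schemes for the Euler equations can be made positive and entropy stable at the fully discrete level. Once shocks are present, however, their strong convergence is usually a hypothesis. We prove it for the one-dimensional full Euler system. The limit may be any piecewise regular solution without vacuum, with shocks, contacts and centered rarefactions of *arbitrary strength*, and the waves may interact.

The key ingredient is a very weak oscillation constraint: the total variation may diverge as $h\to0$, but more slowly than $\log(1/h)$. This constraint is imposed by a conservative, entropy-dissipating projection. It yields a scale on which the numerical solution looks locally like a single Rankine–Hugoniot front, and on that scale the relative entropy method with shifts applies. In Lagrangian coordinates, with safeguards for extreme states, we obtain discontinuous Galerkin schemes of every degree that converge *with no assumption on the numerical solution*. Without the safeguards, in Eulerian or Lagrangian coordinates, convergence holds whenever the computed states stay in a compact set.

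## 1. Introduction

Positivity, cell entropy inequalities and oscillation control can now be enforced together in fully discrete finite volume (FV) and discontinuous Galerkin (DG) methods. The EPO framework of Wu [27] obtains all three from the scaling limiter of Zhang and Shu [28], and related entropy limiters appear in [20, 25]. These properties are wanted because they should lead to the physical solution. For such limiters the available statement is of Lax–Wendroff type: *if* the approximations converge strongly, the limit is an entropy solution [25]. This paper proves the convergence itself.

The classical approaches do not reach this problem. Compensated compactness treats $2\times2$ systems [9]. Total variation bounds hold for Glimm's scheme [13, 24] and, for small data, the semidiscrete upwind scheme [2], but they can fail for Godunov's scheme [1]. The stability theory of discrete profiles in [21] concerns weak shocks. Measure-valued methods [11, 12] identify the limit when the exact solution is Lipschitz.

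Our starting point is the relative entropy method of Dafermos [7] and DiPerna [8]. Chen, Frid and Li [6] used it to prove uniqueness of large Riemann solutions in $BV$. Leger and Vasseur [18] and Kang and Vasseur [14] developed shifts and weights at shocks. Krupa [15, 16] treated a shock between nonconstant states, and Riemann solutions, and [4, 5] treat small $BV$ solutions. These results compare exact solutions and need *strong traces* along the shift curves. A numerical shock layer supplies no such traces, since it may emit oscillations on every scale.

We recover traces from the constraint

$$
\operatorname{TV}(U^n)\le M_h,\qquad M_h\to\infty,\qquad M_h=o(\log(1/h)).\tag{1.1}
$$

Because $M_h\to\infty$, the entropy inequality makes the cost of imposing (1.1) vanish. Because $M_h=o(\log(1/h))$, there is too little variation to occupy all dyadic scales. The bound (1.1) gives no compactness by itself.

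The main results are the following.

1. A safeguarded scheme in Lagrangian coordinates converges to every piecewise regular solution, with a fixed ratio $\Delta t/h$ and no assumed bound (Theorem 7.4). This covers the Sod, Lax and Leblanc problems and collisions of strong waves.
2. Any consistent, conservative, entropy-stable step that preserves a compact state set may be used. The EPO Runge–Kutta DG step of any degree is an example (Proposition 3.3).
3. Without safeguards, and also in Eulerian coordinates, boundedness implies convergence (Theorem 8.1).
4. When the unlimited Runge–Kutta DG method approximates a smooth solution, the scheme can be arranged to coincide with it, so no order is lost (Proposition 8.2).

**Table 1.** The role of each constraint in the proof.

| Constraint | What is enforced | What it provides |
|---|---|---|
| Entropy | One cell entropy inequality | Relative entropy balance; consistency of the corrections |
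| Positivity | Values in a compact convex set $G$ | A fixed time step; uniform constants |
| Oscillation | The bound (1.1) | Single fronts on one intermediate scale |

The results have three limitations. They give no rate. The solution class excludes the formation of a new shock by gradient blow-up. Finally, one safeguard is not conservative, although it acts only on states outside a compact set that may be chosen arbitrarily large.

Section 2 fixes the setting, and Sections 3 and 4 construct the scheme. Section 5 finds the intermediate scale, Section 6 proves the inequality needed at a shock, and Section 7 proves convergence. Section 8 treats Eulerian schemes and smooth solutions.

## 2. Preliminaries

### 2.1. Equations and relative energy

Let $\gamma>1$ and let $x\in\mathbb T=\mathbb R/\mathbb Z$ be the mass coordinate. The Euler equations are

$$
U_t+F(U)_x=0,\qquad U=(v,u,E),\qquad F(U)=(-u,p,pu),\tag{2.1}
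$$

where

$$
\theta=(\gamma-1)(E-u^2/2),\qquad p=\theta/v,\qquad S=\log v+\frac{\log\theta}{\gamma-1}.
$$

The state space is $\Omega=\{v>0,\ \theta>0\}$. The wave speeds are $0$ and $\pm a(U)$, with $a=\sqrt{\gamma p/v}$. The entropy $\eta=-S$ has a positive definite Hessian and zero flux.

Bars denote quantities evaluated at a reference state $V$. With $f(s)=s-1-\log s$, the relative entropy is

$$
\eta(U|V)=\eta(U)-\eta(V)-\eta'(V)\cdot(U-V)
=\frac{(u-\bar u)^2}{2\bar\theta}+f(v/\bar v)+\frac{f(\theta/\bar\theta)}{\gamma-1}.\tag{2.2}
$$

As in [6], we use the relative energy

$$
\mathcal H(U|V)=\bar\theta\,\eta(U|V)=\bar\theta\,\eta(U)+\bar b\cdot U+\bar c,\qquad \bar b=(\bar p,-\bar u,1),
$$

where $\bar c$ depends only on $V$. On compact sets $\mathcal H$ is comparable to $|U-V|^2$. Its flux is $(u-\bar u)(p-\bar p)=\bar b\cdot F(U)+\bar u\bar p$.

Write $\partial^*$ for a derivative taken with $U$ held fixed. For any Lipschitz field $V(t,x)$, Gibbs' relation gives

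$$
\begin{aligned}
\Xi&:=\partial_t^*\mathcal H+\partial_x^*[(u-\bar u)(p-\bar p)]\\
&=-(\bar u_t+\bar p_x)(u-\bar u)+\bar p_t(v-\bar v)-\bar\theta_t(S-\bar S)-\bar u_x(p-\bar p).
\end{aligned}\tag{2.3}
$$

If $V$ solves (2.1), then $\bar S_t=0$. In the variables $(v,S)$ we have $\theta_v=-p_S$, so in that case

$$
\Xi=-\bar u_x\,p(U|V),\qquad p(U|V):=p-\bar p-\bar p_v(v-\bar v)-\bar p_S(S-\bar S).\tag{2.4}
$$

The function $p=\exp((\gamma-1)S-\gamma\log v)$ is convex in $(v,S)$. Hence $0\le p(U|V)\le C\mathcal H(U|V)$ on compact sets.

### 2.2. The class of exact solutions

A *1-shock* is a Rankine–Hugoniot triple $(V_L,V_R,\bar\sigma)$ with $V_L\ne V_R$ and $\bar\sigma<-a(V_L)$. A *3-shock* is its mirror image under $(x,u)\mapsto(-x,-u)$.

**Definition 2.1 (Piecewise regular solutions).** Let $V\in C([0,T];L^2(\mathbb T))$ be a weak solution of (2.1) with values in a compact subset of $\Omega$. We call $V$ *piecewise regular* if every point $(t_0,x_0)$ with $t_0<T$ has the following property. After translating the point to the origin, there is $\delta>0$ such that each of

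$$
R_-=(0,\delta)\times(-\delta,0),\qquad R_+=(0,\delta)\times(0,\delta)
$$

is of one of two types.

- **(R)** $V$ is Lipschitz on $R_\pm\cap\{t>t'\}$ for every $t'>0$, and $\bar u_x$ is bounded below on $R_\pm$.
- **(S)** A $C^1$ curve $x=\bar X(t)$ from the origin divides $R_\pm$ into two parts, and $V$ is Lipschitz on each. The limits at the origin form a 1-shock in $R_-$, or a 3-shock in $R_+$.

**Remark 2.2.** A contact of any size may lie on $x=0$. The Rankine–Hugoniot conditions make $\bar u$ and $\bar p$ continuous across it. Type (R) includes centered rarefactions. The definition thus describes the wave pattern of a generalized Riemann problem [19]. It looks only forward in time, so any number of waves may collide at a point. Every vacuum-free Riemann solution has this structure, and the periodic setting is no restriction for such data because the period can be rescaled.

### 2.3. State sets

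**Assumption 2.3 (Nested state sets).** The sets $K_0\subset K_1\subset K_2\subset G\subset\Omega$ are compact and convex, and each lies in the interior of the next. For all $P,P'\in K_0$ and $W\in\Omega\setminus K_1$,

$$
\eta(P|W)\ge2\eta(P|P'),\qquad \eta(W|P')\ge\eta(P|P')+1.\tag{2.5}
$$

By (2.2), both left-hand sides tend to infinity as $W$ leaves compact subsets of $\Omega$. Hence $K_0$ may be arbitrary, and every sufficiently large $K_1$ works. The exact solution will take its values inside $K_0$. We fix $U_*\in K_0$ and set

$$
d=\operatorname{dist}(K_1,\mathbb R^3\setminus K_2),\qquad c_*=\frac{d^2}{4\operatorname{diam}G}.
$$

### 2.4. Grid functions

Divide $\mathbb T$ into cells $I_j$ of length $h$. Given positive quadrature weights $\omega_1,\dots,\omega_L$ with sum one, divide each cell into subcells of lengths $\omega_\nu h$. A nodal array $U_{j,\nu}$ is identified with the corresponding piecewise constant function. We write $\langle\cdot\rangle_I$ for the mean over $I$, so $\langle\eta(U)\rangle_{I_j}$ is the quadrature entropy of [27].

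Total variation is measured in the Euclidean norm. The time step is $\Delta t=\lambda h$ with $\lambda$ fixed, and $U_h(t)=U^n$ for $n\Delta t\le t<(n+1)\Delta t$. Positive constants $c,C$ are independent of $h$, and $o(1)$ refers to $h\to0$.

## 3. Weak cell-average budgets on a compact state set

We make $G$ invariant by truncating the flux without changing the entropy. In the entropy variables $\mathsf v=\eta'(U)$ one has $F=\nabla_{\mathsf v}\Psi$, where $\Psi=\mathsf v\cdot F$. Choose $\chi\in C_c^\infty(\operatorname{int}G)$ equal to one near $K_2$, and define

$$
\tilde F=\nabla_{\mathsf v}(\chi\Psi),\qquad \tilde q=\mathsf v\cdot\tilde F-\chi\Psi .
$$

Both functions extend smoothly by zero to $\mathbb R^3$, and $\tilde q'=\eta'\tilde F'$. On $K_2$ we have $\tilde F=F$ and $\tilde q=0$. The corresponding relative flux is

$$
\mathcal G(U|V)=\bar\theta\,\tilde q(U)+\bar b\cdot\tilde F(U)+\bar u\bar p .
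$$

It equals $(u-\bar u)(p-\bar p)$ for $U\in K_2$.

**Lemma 3.1 (Two-point inequality, after Lax [17]).** *If $\alpha$ is large enough, then for all $U_L,U_R\in G$ the state*

$$
H_\alpha(U_L,U_R)=\frac{U_L+U_R}2-\frac{\tilde F(U_R)-\tilde F(U_L)}{2\alpha}
$$

*belongs to $G$, and*

$$
\eta(H_\alpha)\le\frac{\eta(U_L)+\eta(U_R)}2-\frac{\tilde q(U_R)-\tilde q(U_L)}{2\alpha}.
$$

*Proof.* Since $\tilde F$ vanishes near $\partial G$, the states $U\pm\tilde F(U)/\alpha$ lie in $G$ for $U\in G$ and large $\alpha$. The state $H_\alpha$ is the mean of two such states.

Now expand about $U_m=(U_L+U_R)/2$. The quantities $\eta'(U_m)\cdot(\tilde F(U_R)-\tilde F(U_L))$ and $\tilde q(U_R)-\tilde q(U_L)$ differ by $O(|U_R-U_L|^2)$. By uniform convexity, the left side of the claimed inequality minus the right side is at most $(-c+C/\alpha+C/\alpha^2)|U_R-U_L|^2$. ∎

The convergence proof needs only the following properties of the underlying method.

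**Assumption 3.2 (Base step).** The base step maps each $G$-valued grid function $U$ to a $G$-valued grid function $\tilde U$. There are numerical fluxes such that

$$
\begin{aligned}
\langle\tilde U\rangle_{I_j}&=\langle U\rangle_{I_j}-\lambda(\hat F_{j+1/2}-\hat F_{j-1/2}),\\
\langle\eta(\tilde U)\rangle_{I_j}&\le\langle\eta(U)\rangle_{I_j}-\lambda(\hat Q_{j+1/2}-\hat Q_{j-1/2})+Ch^{3/2},
\end{aligned}\tag{3.1}
$$

and, everywhere on $I_j$,

$$
|\tilde U-U|+|\hat F_{j\pm1/2}-\tilde F(U)|+|\hat Q_{j\pm1/2}-\tilde q(U)|\le C\operatorname{osc}_jU.\tag{3.2}
$$

Here $\operatorname{osc}_jU$ is the oscillation of $U$ over a fixed number of cells around $I_j$.

**Proposition 3.3 (The EPO step).** *Consider the DG method of degree $k\ge1$ for $\tilde F$, represented at $L=k+1$ Gauss–Lobatto nodes, with the Lax–Friedrichs flux of parameter $\alpha$. Use a strong-stability-preserving Runge–Kutta method with coefficient $\mathcal C_{\rm SSP}$, and let $\lambda\alpha\le\mathcal C_{\rm SSP}\,\omega_1$. After each stage, scale toward the cell average as little as is needed to have nodal values in $G$ and quadrature entropy within the stage budget of [27, §7.2]. Then Assumption 3.2 holds.*

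*It also holds if each budget is increased by $h^{3/2}$, or if further scaling is applied.*

*Proof.* We recall the argument of [27, §§3.3, 7.2]. For $\lambda\alpha\le\omega_1$, the forward Euler cell average is the convex combination

$$
\sum_\nu\omega_\nu U_{j,\nu}-\lambda\alpha(U_{j,1}+U_{j,L})
+\lambda\alpha H_\alpha(U_{j-1,L},U_{j+1,1})+\lambda\alpha H_\alpha(U_{j,1},U_{j,L}).
$$

By Lemma 3.1 it lies in $G$. Its entropy is at most $\langle\eta(U)\rangle_{I_j}-\lambda(\hat Q_{j+1/2}-\hat Q_{j-1/2})$, where $\hat Q$ is the Lax–Friedrichs flux of $(\eta,\tilde q)$.

Each stage is a convex combination of forward Euler steps, and its budget is the same combination of these bounds. The constant state given by the stage average is therefore feasible, so the scaling exists. Further scaling preserves both constraints by convexity. Induction over the stages gives (3.1), with the stage fluxes combined using the Runge–Kutta weights.

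Since $\tilde F$ is globally Lipschitz, a forward Euler step changes nodal values by at most $C$ times the local oscillation. The same is true of a scaling, and (3.2) follows. ∎

## 4. The oscillation module and the complete scheme

### 4.1. Projection onto a total variation ball

The oscillation module is the constrained form of total variation denoising [23]. Conservative filters that control the variation go back to [10].

**Lemma 4.1 (Properties of the projection).** *Let $\tilde U$ be a $G$-valued grid function. Let $U$ be its $L^2$ projection onto the grid functions with $\operatorname{TV}\le M$, where $M>0$. Then $U$ is $G$-valued. There are $\mu\ge0$ and Lipschitz functions $z,z^\eta$ with $|z|+|z^\eta|\le C\mu$ such that*

$$
U=\tilde U+\Delta t\,z_x,\qquad \eta(U)\le\eta(\tilde U)+\Delta t\,z^\eta_x .
$$

*Moreover,*

$$
\int(\eta(\tilde U)-\eta(U))\ge c\mu M\Delta t,\qquad \int(\tilde U-U)\cdot U=\mu M\Delta t.\tag{4.1}
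$$

*Proof.* Number the subcells by $i$, with lengths $h_i$. The optimality conditions give

$$
h_i(U_i-\tilde U_i)=\Delta t\,(z_{i+1/2}-z_{i-1/2}),\qquad |z_{i+1/2}|\le\mu .
$$

Here $z_{i+1/2}=\mu(U_{i+1}-U_i)/|U_{i+1}-U_i|$ at each nonzero jump, and $\mu=0$ unless $\operatorname{TV}(U)=M$. Multiplying by $U_i$ and summing gives the identity in (4.1).

For a convex $C^1$ function $e$, put

$$
z^e_{i+1/2}=\tfrac12z_{i+1/2}\cdot(e'(U_i)+e'(U_{i+1})),\qquad
d_{i+1/2}=z_{i+1/2}\cdot(e'(U_{i+1})-e'(U_i))\ge0 .
$$

Convexity yields

$$
h_i(e(U_i)-e(\tilde U_i))\le\Delta t\,(z^e_{i+1/2}-z^e_{i-1/2})-\tfrac{\Delta t}2(d_{i+1/2}+d_{i-1/2}).
$$

Summing with $e=\operatorname{dist}(\cdot,G)^2$ shows that $U$ is $G$-valued. For $e=\eta$ we then have $d_{i+1/2}\ge c\mu|U_{i+1}-U_i|$. Linear interpolation of $z$ and $z^\eta$ completes the proof. ∎

### 4.2. The safeguarded scheme

Let $M_h$ satisfy the growth conditions in (1.1). Put $\tau=h^{1/8}$ and $\beta(U)=\min\{1,\operatorname{dist}(U,K_1)/d\}$.

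**Procedure 4.2 (One time step).** Start from a $G$-valued $U^n$ with $\operatorname{TV}(U^n)\le M_h$.

1. *Relaxation.* Set $U'=U^n-(\Delta t/\tau)\beta(U^n)(U^n-U_*)$.
2. *Base step.* Advance $U'$ to $\tilde U$.
3. *Projection.* Let $U''$ be the projection of $\tilde U$ onto $\{\operatorname{TV}\le M_h\}$.
4. *Mixing.* Starting from $U=U''$, look for an interval $I$, made of subcells, such that
$$
|I|\le\tau,\qquad\langle U\rangle_I\notin K_1,\qquad\langle|U-\langle U\rangle_I|\rangle_I\ge c_* .\tag{4.2}
$$
Replace $U$ on $I$ by $\langle U\rangle_I$, and repeat until no such interval remains. The result is $U^{n+1}$.

Steps 1 and 4 do nothing while the states lie in $K_1$, and step 3 does nothing while the variation is at most $M_h$. Step 1 makes the truncated flux rarely matter. Step 4 prevents a moderate state from bordering a state at which the flux is truncated.

By convexity and the second inequality in (2.5), relaxation moves the solution closer to every moderate state:

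$$
\eta(U'|P)\le\eta(U^n|P)-\frac{\Delta t}\tau\beta(U^n)\qquad\text{for all }P\in K_0.\tag{4.3}
$$

A mixing preserves $G$ and does not increase the variation. For every $P\in\Omega$ it satisfies

$$
\int_I\eta(U|P)-\int_I\eta(\langle U\rangle_I|P)=\int_I\eta(U|\langle U\rangle_I)\ge c|I|.\tag{4.4}
$$

In particular, step 4 terminates.

**Proposition 4.3 (Flux form and global budgets).** *For each $n$ there are periodic functions $\Phi,Q$, a number $\mu_n\ge0$ and a function $\varepsilon_n\ge0$ such that*

$$
\begin{gathered}
U''=U'-\Delta t\,\Phi_x,\qquad \eta(U'')\le\eta(U')-\Delta t\,Q_x+Ch^{3/2},\\
|\Phi-\tilde F(U^n)|+|Q-\tilde q(U^n)|\le C\mu_n+\varepsilon_n,\qquad\|\varepsilon_n\|_{L^1}\le Ch^{1/3}.
\end{gathered}\tag{4.5}
$$

*Summing over all steps and all mixings up to time $T$,*

$$
\sum_n\mu_n\Delta t\le\frac C{M_h},\qquad \sum_I|I|\le C,\qquad\sum_n\Delta t\,|\{U^n\notin K_2\}|\le C\tau.\tag{4.6}
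$$

*Proof.* On $I_j$ define

$$
\Phi^0(x)=\hat F_{j-1/2}-\frac1{\Delta t}\int_{x_{j-1/2}}^x(\tilde U-U'),\qquad
Q^0(x)=\hat Q_{j-1/2}-\frac1{\Delta t}\int_{x_{j-1/2}}^x(\eta(\tilde U)-\eta(U')-e_j),
$$

where

$$
e_j=\langle\eta(\tilde U)-\eta(U')\rangle_{I_j}+\lambda(\hat Q_{j+1/2}-\hat Q_{j-1/2})\le Ch^{3/2}.
$$

Both functions are continuous across cell interfaces. Set $\Phi=\Phi^0-z$ and $Q=Q^0-z^\eta$, with $z$, $z^\eta$ and $\mu_n$ from Lemma 4.1. By (3.2) we may take $\varepsilon_n=C(\operatorname{osc}_jU'+\Delta t/\tau)$ on $I_j$. Since $\operatorname{TV}(U')\le2M_h$ for small $h$, this proves (4.5).

The nonnegative quantity $\int\eta(U|U_*)$ grows by at most $Ch^{3/2}$ in a base step. In the other steps it decreases by the amounts in (4.1), (4.3) and (4.4). Since $\beta=1$ outside $K_2$, (4.6) follows. ∎

Sections 5–7 use steps 2 and 3 only through this proposition, the bound $\operatorname{TV}(U^n)\le CM_h$, and the inclusion of all states in $G$.

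## 5. A scale on which the numerical solution has single fronts

A *single front* is a function $W(t,x)$ equal to $U_-\in G$ on the left of a line of speed $\sigma$ and to $U_+\in G$ on its right, with two properties:

- $\tilde F(U_+)-\tilde F(U_-)=\sigma(U_+-U_-)$;
- if one of $U_\pm$ lies in $K_1$, then the other lies in $K_2$.

Constants are included. The selection of a scale below is in the spirit of quantitative differentiation [3].

**Proposition 5.1 (Selection of a scale).** *There are a multiple $r=r_h\in[h^{1/4},h^{1/6}]$ of $\Delta t$ and a family of "good" time slabs $J=[kr,(k+1)r)\subset[0,T]$ with the following properties.*

(a) *The sum $Y=\sum_I\min\{r,|I|^2/r\}$ over all mixings tends to zero.*

(b) *The good slabs cover $[0,T]$ up to measure $o(1)$. No step starting in a good slab contains a mixing with $|I|\ge r$.*

(c) *For each fixed $R$ there are numbers $\epsilon_h\to0$ such that, for every good slab $J$ and every $x_0$, some single front $W$ satisfies*

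$$
\int_J\int_{|x-x_0|<Rr}|U_h-W|\,dx\,dt\le\epsilon_hr^2 .
$$

*Proof. Step 1: choice of $r$.* Let $\mathcal R$ be the set of numbers $2^i\Delta t$ in $[h^{1/4},h^{1/6}]$. Then $\#\mathcal R\ge c\log(1/h)$, so $\epsilon=(M_h/\#\mathcal R)^{1/4}$ tends to zero.

For each $n$, cut $\mathbb T$ into at most $CM_h/\epsilon$ open arcs on each of which $U^n$ varies by at most $\epsilon$. Let $r\,\Theta_n(r)$ be the total length of the arcs that are no longer than $r/\epsilon$. An arc of length $l$ contributes at most $\sum_{r\ge\epsilon l}l/r\le2/\epsilon$ to $\sum_{r\in\mathcal R}\Theta_n(r)$. Hence

$$
\sum_{r\in\mathcal R}\Theta_n(r)\le CM_h/\epsilon^2=C\epsilon^2\,\#\mathcal R .
$$

Similarly, $\sum_{r\in\mathcal R}Y(r)\le4\sum_I|I|\le C$. Together with (4.6), this gives an $r\in\mathcal R$ for which

$$
\pi_h:=\sum_n\Delta t\,(\Theta_n(r)+\mu_n)+Y(r)\to0 .
$$

Let $r\pi_J$ be the part of this sum that comes from steps starting in $J$, and call $J$ good if $\pi_J\le\pi_h^{1/2}$. Statements (a) and (b) follow for small $h$.

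*Step 2: compactness on good slabs.* To prove (c), take any sequence of good slabs and centers, with $h\to0$. Put $w_h(s,y)=U_h(kr+rs,x_0+ry)$. It suffices to show that a subsequence converges to a single front in $L^1([0,1]\times[-R,R])$.

Test Procedure 4.2 with $g\in C^1_c(\mathbb R)$. A mixing changes $\int gw_h\,dy$ by at most $C_g(|I|/r)^2$. By (4.5), therefore,

$$
\left|\int g\,(w_h(s_2)-w_h(s_1))\,dy-\int_{s_1}^{s_2}\!\!\int g'\tilde F(w_h)\,dy\,ds\right|
\le C_g\Big(\pi_J+\frac{h^{1/3}}r+\frac r\tau\Big)=o(1).\tag{5.1}
$$

Along a subsequence, $w_h(s)$ thus converges weak-$*$ for every $s$ to a weakly continuous limit $w(s)$.

A window of length $r/\epsilon$ meets at most two arcs longer than $r/\epsilon$. On $|y|<1/(2\epsilon)$, the function $w_h(s)$ is therefore within $\epsilon$ of a $G$-valued function with at most one jump, outside a set of measure $\Theta_{n(s)}(r)$. Here $n(s)$ is the time level corresponding to $s$. Since $\int_0^1\Theta_{n(s)}\,ds\le\pi_J$, along a further subsequence this measure tends to zero for almost every $s$.

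The $G$-valued step functions with at most one jump form a compact subset of $L^1_{\rm loc}(\mathbb R)$. Hence $w_h(s)\to w(s)$ strongly for almost every $s$. By weak continuity, $w(s)$ is such a step function for every $s$. By (5.1), $w_s+\tilde F(w)_y=0$.

*Step 3: identification of the limit.* Test this equation with $N^{-1}g(y/N)$, where $g$ is supported on one side of the origin, and let $N\to\infty$. This shows that $U_\pm=w(s,\pm\infty)$ do not depend on $s$. If they differ, let $y(s)$ be the position of the jump. Testing with $g(y/N)$, where $g(0)=1$, gives

$$
(y(s_2)-y(s_1))(U_+-U_-)=(s_2-s_1)(\tilde F(U_+)-\tilde F(U_-)).
$$

The jump thus moves on a line and satisfies the Rankine–Hugoniot condition.

Finally, suppose that one state lies in $K_1$ and the other lies outside $K_2$. At a time $s>0$ of strong convergence, take a unit interval in which the first state occupies the fraction $d/(2\operatorname{diam}G)$. The mean of $w(s)$ there is at distance at least $d/2$ from $K_1$, and its mean deviation is at least $2c_*$. Since $h\ll r\ll\tau$, a nearby union of subcells satisfies (4.2) for small $h$. This contradicts the termination of step 4. ∎

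## 6. A pointwise inequality at a shock

For a 1-shock $(V_L,V_R,\bar\sigma)$ and a weight $A$, define

$$
D(U_-,U_+,\sigma)=(\mathcal G-\sigma\mathcal H)(U_+|V_R)-A\,(\mathcal G-\sigma\mathcal H)(U_-|V_L).
$$

The next lemma is a form of the $a$-contraction inequality of [14], with the coercivity in the speed obtained in [15]. We give a direct proof that allows for the truncated flux.

**Lemma 6.1 (Shock inequality).** *Fix a 1-shock $(V_L^0,V_R^0,\bar\sigma^0)$ with states in $\operatorname{int}K_0$. There are a closed ball $B\subset K_0$ centered at $V_L^0$ and constants $A\ge1$, $c>0$, $\Lambda>\operatorname{Lip}\tilde F$ and $\sigma_0$, with $-\Lambda<\bar\sigma^0<\sigma_0<0$, for which the following holds. Set $\kappa=\sigma_0$ on $B$ and $\kappa=-\Lambda$ on $G\setminus B$. Then, for every 1-shock close enough to the fixed one:*

(a) *$D(U,U,\kappa(U))\le-c(\kappa(U)-\bar\sigma)^2$ for all $U\in G$.*

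(b) *$D(U_-,U_+,\sigma)\le-c(\sigma-\bar\sigma)^2$ for every nonconstant single front with $\sigma\le\kappa(U_-)$.*

(c) *$\mathcal H(U|V_R)-\frac12\theta_R\,\eta(U|W)\le A\mathcal H(U|V_L)$ for all $U\in G$ and $W\in G\setminus K_1$.*

*Proof. Step 1: the Hugoniot curve.* For $\sigma<-a(U)$ there is exactly one state $U^\sharp(U,\sigma)\ne U$ joined to $U$ by a Rankine–Hugoniot jump of (2.1) with speed $\sigma$. It depends smoothly on $(U,\sigma)$. With $z=\sigma^2/a(U)^2$,

$$
\frac{p^\sharp}p=\frac{2\gamma z-\gamma+1}{\gamma+1},\qquad\frac{v^\sharp}v=\frac{(\gamma-1)z+2}{(\gamma+1)z}.
$$

Take $U=V_L$ and $j=-\sigma$, and put $\Sigma(j)=j(S^\sharp-S_L)$. Differentiation gives

$$
j\frac{dS^\sharp}{dj}=4\gamma\,\frac{z-1}{2\gamma z-\gamma+1}\cdot\frac{z-1}{(\gamma-1)z+2}.
$$

For $z>1$ both fractions are positive and have positive derivatives. Since $\Sigma'=S^\sharp-S_L+j\,dS^\sharp/dj$, we get $\Sigma''>0$ for $j>a(V_L)$.

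Let $\Gamma(U,\sigma)=(u-u_R)(p-p_R)-\sigma\mathcal H(U|V_R)$. The Rankine–Hugoniot conditions imply

$$
\Gamma(U^\sharp(V_L,\sigma),\sigma)=\Gamma(V_L,\sigma)-\theta_R\Sigma(j).
$$

The first term on the right is affine in $j$. The left side vanishes to second order at $\bar j=-\bar\sigma$, because $\Gamma=O(|U-V_R|^2)$. Therefore

$$
\Gamma(U^\sharp(V_L,\sigma),\sigma)=-\theta_R\big[\Sigma(j)-\Sigma(\bar j)-\Sigma'(\bar j)(j-\bar j)\big].\tag{6.1}
$$

Letting $j\downarrow a(V_L)$ gives $\Gamma(V_L,-a(V_L))<0$.

*Step 2: choice of constants.* Choose $\sigma_0\in(\bar\sigma^0,-a(V_L^0))$ so that $\Gamma(V_L^0,\sigma_0)<0$ for the fixed shock. The Hessian of $(\mathcal G-\sigma_0\mathcal H)(\cdot|V_L)$ at $V_L$ is $\theta_L\eta''(F'-\sigma_0)$. It is positive definite because $\sigma_0$ lies below all wave speeds. Choose $B$ so small that, for $U\in B$, $\sigma\le\sigma_0$ and all nearby shocks,

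$$
\sigma_0<-a(U),\qquad\Gamma(U,\sigma_0)\le-c,\qquad(\mathcal G-\sigma\mathcal H)(U|V_L)\ge c|U-V_L|^2.\tag{6.2}
$$

This proves (a) on $B$.

Keep $V_L$ in the concentric ball of half the radius, so that $\mathcal H(U|V_L)\ge c$ on $G\setminus B$. Choose $\Lambda>\max\{|\bar\sigma^0|,\operatorname{Lip}\tilde F\}$ with $(\mathcal G+\Lambda\mathcal H)(U|V_L)\ge1$ there. For every large $A$, both (a) and (c) then hold on $G\setminus B$. On $B\subset K_0$, the left side of (c) is nonpositive by (2.5).

*Step 3: proof of (b).* Since $|\sigma|\le\operatorname{Lip}\tilde F<\Lambda$, the hypothesis forces $U_-\in B$ and $\sigma\in[-\Lambda,\sigma_0]$. The definition of a single front then gives $U_+\in K_2$. Both fluxes are untruncated, so $U_+=U^\sharp(U_-,\sigma)$.

On the relevant compact sets, $|\nabla_U\Gamma|\le C|U-V_R|$ and

$$
|U^\sharp(U,\sigma)-V_R|\le C(|U-V_L|+|\sigma-\bar\sigma|).
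$$

Together with (6.1), these bounds give

$$
\Gamma(U_+,\sigma)\le-c(\sigma-\bar\sigma)^2+C|U_--V_L|\,(|U_--V_L|+|\sigma-\bar\sigma|).
$$

Young's inequality and (6.2) prove (b) once $A$ is large. ∎

## 7. The one-dimensional convergence theorem

### 7.1. Testing the scheme

**Lemma 7.1 (Relative energy in one step).** *Let $w\ge0$ be a bounded weight and let $\psi:\mathbb T\to K_0$ be a reference field. Suppose that $g=w\,(\bar\theta,\bar b,\bar u\bar p)$, evaluated at $\psi$, is Lipschitz. Then*

$$
\begin{aligned}
\int w\,[\mathcal H(U''|\psi)-\mathcal H(U^n|\psi)]
\le{}&\Delta t\int\partial_x^*[w\,\mathcal G(U^n|\psi)]\\
&+C\Delta t\,\big(\mu_n\operatorname{TV}(g)+h^{1/3}\operatorname{Lip}(g)+h^{1/2}\|w\|_\infty\big).
\end{aligned}
$$

*A mixing on $I$ increases $\int w\mathcal H(U|\psi)$ by at most $C|I|^2\operatorname{Lip}(g|_I)$.*

*Proof.* By (4.3), relaxation does not increase $\mathcal H(\cdot|\psi)$ at any point. Test the two relations in the first line of (4.5) with $w\bar b$ and $w\bar\theta\ge0$, and use $\int(w\bar u\bar p)_x=0$. This gives the inequality.

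For a mixing, freeze $g$ at one point of $I$. The frozen part is nonpositive by Jensen's inequality, and the remainder has the stated size. ∎

Let $V$ be piecewise regular, with values in a compact subset of $\operatorname{int}K_0$. Put

$$
e(t)=\limsup_{h\to0}\|U_h(t)-V(t)\|^2_{L^2}.
$$

**Lemma 7.2 (No instantaneous loss).** *There is a function $m$ with $m(0+)=0$ such that, for all $s$ and $s'>0$,*

$$
\limsup_{h\to0}\ \sup_{s\le t\le\min\{s+s',T\}}\|U_h(t)-V(t)\|_{L^2}^2\le Ce(s)+m(s').
$$

*Proof.* Apply Lemma 7.1 with $w=1$ and with $\psi$ a fixed mollification of $V(s)$. By (4.6),

$$
\int\mathcal H(U_h(t)|\psi)\le\int\mathcal H(U_h(s)|\psi)+C\operatorname{Lip}(\psi)(t-s)+o(1).
$$

Since $V\in C([0,T];L^2)$, its mollifications converge uniformly in $s$. Choose the mollification radius first and $s'$ afterwards. ∎

### 7.2. Propagation across one wave pattern

**Proposition 7.3 (Local convergence).** *Suppose $e(t_0)=0$ with $t_0<T$. For each $x_0$ there are a neighborhood of $x_0$ and a $\delta'>0$ such that $U_h(t)\to V(t)$ in $L^2$ on that neighborhood for all $t\in[t_0,t_0+\delta']$.*

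*Proof.* Translate $(t_0,x_0)$ to the origin. We treat the case in which $R_-$ has type (S) and $R_+$ has type (R). The shock construction below involves only $x<0$. If $R_+$ has type (S), add its mirror image on $x>0$. If $R_-$ has type (R), omit it.

Let $V_L(t)$ and $V_R(t)$ be the traces of $V$ on $\bar X$, and let $\bar\sigma=\bar X'$. Apply Lemma 6.1 to their limits at $t=0$. Choose $\Lambda_1$ with $|\mathcal G|\le\Lambda_1\mathcal H$ on $G\times K_0$.

The number $\delta$ of Definition 2.1 may be decreased, and it will be fixed in Step 5. Choose $\delta'$ so that $(\Lambda+\Lambda_1+1)\delta'\le\delta/12$ and so that Lemma 6.1 applies, with $-\Lambda<\bar\sigma<\sigma_0$, for $t\le\delta'$. Fix $t_1\in(0,\delta')$. Constants $c,C$ are independent of $t_1$ and $\delta$. Constants $C_1$ and terms $o(1)$ may depend on both.

Take $r$, $Y$ and $\epsilon_h$ from Proposition 5.1 with $R=\Lambda+1$, and set

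$$
\ell=r\max\{\epsilon_h,Y,h^{1/12}\}^{1/2},\qquad\varrho=\tau^{1/2}.
$$

Then $\ell\ll r\ll\tau\ll\varrho\ll1$. Each of $\epsilon_hr/\ell$, $Yr/\ell$ and $h^{1/3}/\ell$ tends to zero.

*Step 1: the shifted shock.* We construct a piecewise linear curve $X(t)$, with jumps, starting from $X(t_1)=\bar X(t_1)$.

At the start of a good slab contained in $[t_1,\delta']$, take the front $W$ of Proposition 5.1(c), centered at the current position of $X$. Let $y(t)$ start at that position and move with speed $\kappa(W)$. If it reaches the discontinuity line of $W$, which has speed $\sigma$, it continues as follows:

- it leaves to the left if $\kappa(U_-)<\sigma$;
- otherwise it leaves to the right if $\kappa(U_+)>\sigma$;
- otherwise it follows the line.

Set $X=y-\ell$, $y$ or $y+\ell$ according as $y$ is to the left of the line, on it, or to its right. If $W$ is constant, set $X=y$. Then $W$ is constant on each of $(X-\ell,X)$ and $(X,X+\ell)$. The two values, together with the speed $X'$, fall under (a) or (b) of Lemma 6.1. There are at most three jumps per slab, each of size at most $2\ell$, so their total size is $O(\ell/r)=o(1)$.

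At all other times let $X'=\sigma_0$. Call a mixing *marked* if $|I|\ge r$ and $I$ meets $[X-\ell,X+\ell]$. Marked mixings do not occur in good slabs, and there are at most $Y/r$ of them. At each one, replace $X$ by $\min\{X,\inf I\}$. This moves $X$ to the left by at most $2|I|$.

Let $Z(t)$ be the sum of these displacements, and put

$$
\xi=X-\bar X,\qquad N(t)=\int_{t_1}^t(X'-\bar\sigma)^2 .
$$

We stop the construction, possibly within a time step, as soon as $Z\ge\delta/12$. Until then $|X|\le\delta/6+o(1)$, and

$$
|X|\ge c(t+Z),\qquad|\xi|\le(tN)^{1/2}+Z+o(1).\tag{7.1}
$$

*Step 2: the functional.* Following the idea of [15], we move the exact solution together with the shock. Define $\psi(t,x)=V(t,\varphi(t,x))$, where

$$
\varphi(t,x)=\begin{cases}x-\xi,&x\le X,\\ x\bar X/X,&X\le x\le0,\\ x,&x\ge0.\end{cases}
$$

By (7.1), $\bar X/X\le C$. In the middle region $|\varphi_t|+|\varphi_x-1|\le C(|\xi'|+|\xi|/|X|)$. Using (7.1) again,

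$$
\int_{|x|<\delta/2}(|\varphi_t|+|\varphi_x-1|)^2
\le C\Big(\xi'^2+\frac{\xi^2}{|X|}\Big)\le C(\xi'^2+N+Z)+o(1).\tag{7.2}
$$

We also smooth the contact. On $|x|\le\varrho$, keep the velocity and pressure of $\psi$, and replace its temperature by the linear interpolant of the values at $\pm\varrho$. For fixed $u$ and $p$ the state is affine in $\theta$. Hence $\psi$ remains in $K_0$ for small $h$.

Let $\zeta=\zeta_0(|x|+\Lambda_1t)$, where $\zeta_0$ is Lipschitz and nonincreasing, equals one on $[0,\delta/3]$, and vanishes on $[\delta/2,\infty)$. Then $\zeta=1$ for $|x|\le\delta/4$. Set

$$
\hat w=\begin{cases}A\min\{1,(X-x)/\ell\},&x\le X,\\ \min\{1,(x-X)/\ell\},&x\ge X,\end{cases}
\qquad w=\zeta\hat w,\qquad\mathcal W(t)=\int w\,\mathcal H(U_h|\psi)\,dx .
$$

The weight vanishes where $\psi$ jumps. The function $g$ of Lemma 7.1 therefore satisfies $\operatorname{TV}(g)\le C_1$ and $\operatorname{Lip}(g)\le C_1/\ell$. Outside $[X-\ell,X+\ell]$ we have $|g_x|\le C_1/\varrho$.

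*Step 3: the balance.* Define

$$
\mathcal P(t)=\int\partial_t^*[w\,\mathcal H(U_h|\psi)]+\partial_x^*[w\,\mathcal G(U_h|\psi)]\,dx .
$$

Let $\Delta_I\mathcal W$ be the change of $\mathcal W$ at a marked mixing, including the displacement of $X$. We claim that

$$
\mathcal W(t)\le\mathcal W(t_1)+\int_{t_1}^t\mathcal P+\sum_{I\text{ marked}}\Delta_I\mathcal W+o(1).\tag{7.3}
$$

Between time levels $U_h$ is constant in time, which produces the $\partial_t^*$ term. At each time level apply Lemma 7.1. The remaining contributions are these.

- The error terms of Lemma 7.1 sum to at most $C_1(1/M_h+h^{1/3}/\ell)$.
- Mixings with $|I|<r$ cost at most $C_1Yr/\ell$ in total.
- Unmarked mixings with $|I|\ge r$ cost at most $C_1(\tau/\varrho)\sum|I|$.
- Each jump of $X$ in a good slab costs at most $C_1\ell$, for a total of $C_1\ell/r$.
- Lemma 7.1 evaluates the $\partial_x^*$ term at the end of the step, while (7.3) integrates it over the step. After integration by parts in $x$, this term varies within a step by at most $CM_h$ times the change of $g$ in the maximum norm. That change is at most $C_1\Delta t/\ell$, except in the $O(1/r)$ steps where $X$ jumps, where it is bounded. The total error is at most $C_1M_h\Delta t/\ell$.

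Each contribution is $o(1)$, which proves (7.3).

*Step 4: the production term.* The derivatives of $\zeta$ contribute a nonpositive amount to $\mathcal P$, by the choice of $\Lambda_1$. The derivatives of $\hat w$ contribute

$$
D_\ell=\big\langle(\mathcal G-X'\mathcal H)(U_h|\psi)\big\rangle_{(X,X+\ell)}
-A\big\langle(\mathcal G-X'\mathcal H)(U_h|\psi)\big\rangle_{(X-\ell,X)} .
$$

On a good slab, replace $U_h$ by $W$, and replace $\psi$ by $V_R(t)$ and $V_L(t)$ on the two intervals. This changes the time integral of $D_\ell$ by at most $C(\epsilon_hr^2/\ell+r\ell)$. Lemma 6.1 bounds the resulting integrand by $-c\,\xi'^2$. The remaining times have measure $o(1)$, and both $D_\ell$ and $\xi'$ are bounded. Hence

$$
\int_{t_1}^tD_\ell\le-cN(t)+o(1).\tag{7.4}
$$

It remains to estimate the derivatives of $\psi$. Where $U_h\notin K_2$, the integrand is at most $C_1/\varrho$, so by (4.6) it contributes at most $C_1\tau/\varrho$. Where $U_h\in K_2$, the integrand is $w\,\Xi$, with $\Xi$ given by (2.3) for the field $\psi$. Formula (2.3) does not contain $\bar\theta_x$, so the strip $|x|\le\varrho$ contributes at most $C_1\varrho$.

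Outside that strip, $\psi_t=V_t+\varphi_tV_x$ and $\psi_x=\varphi_xV_x$. The derivative $V_x$ is bounded on the side where $\varphi\ne x$, and the exact velocity gradient is bounded below on both sides. Thus (2.3) and (2.4) give

$$
\Xi\le C\mathcal H(U_h|\psi)+C|U_h-\psi|\,(|\varphi_t|+|\varphi_x-1|).
$$

Apply Young's inequality and (7.2), and absorb the $\xi'^2$ term into (7.4). We obtain

$$
\int_{t_1}^t\mathcal P\le-cN(t)+C\int_{t_1}^t(\mathcal W+N+Z)+o(1).\tag{7.5}
$$

*Step 5: marked mixings.* Let $U$ be the state before a marked mixing, and let $W=\langle U\rangle_I$, so that $W\notin K_1$. At a cost $C\ell$, we may discard the $\ell$-neighborhoods of the old and new positions of $X$, and take $\hat w$ to be $A$ on the left and $1$ on the right.

Outside $I$, the weight is then unchanged and $\psi$ changes by at most $C|I|$. Since $w$ is supported in an interval of length $\delta$, this region contributes at most $C\delta|I|$.

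On $I$, the field $\psi$ is within $C|I|$ of $V_L(t)$ on the left of $X$ and of $V_R(t)$ on its right. After the displacement, all of $I$ lies on the right. By (4.4),

$$
\int_I\mathcal H(W|V_R)=\int_I\Big[\mathcal H(U|V_R)-\tfrac12\theta_R\,\eta(U|W)\Big]-\tfrac12\theta_R\int_I\eta(U|W).
$$

The bracket is at most $\mathcal H(U|V_R)$. By Lemma 6.1(c), it is also at most $A\mathcal H(U|V_L)$. It is therefore bounded by the old integrand on either side of the old position. The last term is at most $-c|I|$. Hence

$$
\Delta_I\mathcal W\le(-c+C\delta+C\tau)|I|+C\ell .
$$

Fix $\delta$ so that $C\delta\le c/2$. Since there are at most $Y/r$ marked mixings,

$$
\sum_{I\text{ marked}}\Delta_I\mathcal W\le-cZ(t)+o(1).\tag{7.6}
$$

*Step 6: conclusion.* By (7.3), (7.5), (7.6) and Gronwall's inequality,

$$
\mathcal W+N+Z\le C\mathcal W(t_1)+o(1)\le Cm(t_1)+o(1).
$$

The last inequality uses Lemma 7.2 and $\xi(t_1)=0$. For small $t_1$ and $h$, the value $Z=\delta/12$ is never reached, so the estimate holds up to time $\delta'$.

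On $|x|\le\delta/4$ we have $\|\psi-V\|^2_{L^2}\le C|\xi|+o(1)$. Together with (7.1), this gives

$$
\limsup_{h\to0}\int_{|x|<\delta/4}|U_h(t)-V(t)|^2\le Cm(t_1)^{1/2},\qquad t_1\le t\le\delta'.
$$

The numbers $C$, $\delta$ and $\delta'$ do not depend on $t_1$. Letting $t_1\to0$ completes the proof. ∎

### 7.3. Global convergence

**Theorem 7.4 (Convergence through strong shocks).** *Let $\gamma>1$, and let $V$ be a piecewise regular solution of (2.1) on $[0,T]$ with values in a compact subset of $\operatorname{int}K_0$. Let $U_h$ be generated by Procedure 4.2 under Assumptions 2.3 and 3.2, with $M_h\to\infty$ and $M_h=o(\log(1/h))$. Suppose that $U^0$ is $G$-valued, that $\operatorname{TV}(U^0)\le M_h$, and that $U^0\to V(0)$ in $L^2$. Then*

$$
\lim_{h\to0}\ \sup_{0\le t\le T}\|U_h(t)-V(t)\|_{L^2(\mathbb T)}=0 .
$$

*Proof.* Let $t_*$ be the supremum of the times $t$ such that $e=0$ on $[0,t]$. Since $e(0)=0$, Lemma 7.2 gives $e(t_*)=0$. If $t_*<T$, apply Proposition 7.3 at $t_*$ and cover $\mathbb T$ by finitely many of its neighborhoods. This gives $e=0$ beyond $t_*$, a contradiction.

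Thus $e\equiv0$. Applying Lemma 7.2 at the points of an arbitrarily fine finite partition of $[0,T]$ gives uniformity in time. ∎

**Remark 7.5.** For $V(0)\in BV$, subcell averages or nodal values are admissible initial data. The scheme uses no information about $V$ beyond its data and a compact set containing its range. The base step need not dissipate entropy strictly, and nothing is assumed about its discrete shock profiles. Since $\int V(t)$ is constant, the conservation defect caused by relaxation tends to zero uniformly in time.

## 8. Realizations: Eulerian schemes and smooth solutions

### 8.1. Schemes without safeguards

In the Eulerian coordinate $y$, the conserved variables are $\mathbf U=(\rho,\rho u,\rho E)$ with $\rho=1/v$, and the entropy pair is $(-\rho S,-\rho uS)$. We consider periodic solutions of total mass one. Such a solution is called piecewise regular if its Lagrangian form is.

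**Theorem 8.1 (Boundedness implies convergence).** *In Eulerian or Lagrangian coordinates, consider a scheme consisting only of a base step followed by the projection onto $\{\operatorname{TV}\le M_h\}$, with $M_h$ as in (1.1). Start it from the subcell averages of the $BV$ data of a piecewise regular solution. Suppose that the computed steps satisfy (3.1) and (3.2) for the true flux and entropy pair, and that their states stay in a compact convex set of admissible states independent of $h$.*

*Then the numerical solution converges to the exact one in $L^2$, uniformly on $[0,T]$.*

*Proof.* In Lagrangian coordinates, choose $K_0$ so that its interior contains all numerical and exact states. Truncation, relaxation and mixing are then inactive, and the proof of Theorem 7.4 applies.

In Eulerian coordinates, Lemma 4.1 and Proposition 4.3 apply with the same proofs. They give the flux form (4.5) from $\mathbf U^n$ to $\mathbf U^{n+1}$, with

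$$
\varepsilon_n\le C,\qquad\|\varepsilon_n\|_{L^1}\le ChM_h,\qquad\sum_n\mu_n\Delta t\le C/M_h .
$$

By (3.2), $\|\tilde{\mathbf U}-\mathbf U^n\|_{L^2}\le C(hM_h)^{1/2}$. Since $\mathbf U^n$ already lies in the total variation ball, the projection property and the identity in (4.1) yield

$$
\|\mathbf U^{n+1}-\mathbf U^n\|_{L^2}+\mu_n\Delta t\le C(hM_h)^{1/2}.\tag{8.1}
$$

Within each step, interpolate the conserved variables and the entropy density linearly in time. Let $\Phi^\rho$ be the mass component of $\Phi$. Define the numerical mass coordinate by $x_y=\rho$, $x_t=-\Phi^\rho$ and $x(0,0)=0$. Its inverse $y_h(t,x)$ is uniformly bi-Lipschitz in $x$. Under this change of variables [26], a balance $P_t+R_y=f$ becomes

$$
(P/\rho)_t+(R-P\Phi^\rho/\rho)_x=f/\rho .
$$

Apply this to $(P,R)=(1,0)$ and to the momentum, energy and entropy balances. Integrating over one step gives the first line of (4.5) for the Lagrangian states.

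Before time averaging, the new fluxes differ from the Lagrangian fluxes of $U^n(x)$ by at most

$$
C\mu_n+C\big(\varepsilon_n+|\mathbf U^{n+1}-\mathbf U^n|\big)(y_h(t,x))
+C\big|\mathbf U^n(y_h(t,x))-\mathbf U^n(y_h(n\Delta t,x))\big| .
$$

The two positions in the last term differ by at most $C(1+\mu_n)\Delta t$. By (8.1), the last two terms therefore have $L^1$ norm at most $CM_h(hM_h)^{1/2}\le Ch^{1/3}$. Thus all of (4.5) holds. The Lagrangian states have variation at most $CM_h$, and $U^0\to V(0)$. With $K_0$ chosen as above, the proof of Theorem 7.4 gives convergence in Lagrangian coordinates.

Finally, $\partial_xy_h=1/\rho$, and $\partial_ty_h$ differs from the numerical velocity by $o(1)$ in $L^1$. Hence $y_h$ converges uniformly to the exact particle map. These maps are uniformly bi-Lipschitz in $x$, so the convergence transfers to Eulerian coordinates. ∎

The one-dimensional Runge–Kutta EPO scheme of [27] satisfies (3.1) and (3.2) at a fixed ratio $\Delta t/h$ whenever its CFL condition holds and the states at which it evaluates fluxes stay in a compact set. If its variation also grows more slowly than $\log(1/h)$, then $M_h$ can be chosen so that the projection never acts. Theorem 8.1 then applies to that scheme unchanged.

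### 8.2. Accuracy for smooth solutions

**Proposition 8.2 (No loss of order).** *Use the base step of Proposition 3.3, with each budget increased by $h^{3/2}$ and no further scaling. Let $V$ be a Lipschitz solution with values in $\operatorname{int}K_0$. Suppose that the unlimited Runge–Kutta DG method for (2.1), with the same data, $\alpha$ and $\lambda$, approximates $V$ to $O(h)$ in the maximum norm. Then, for small $h$, Procedure 4.2 produces exactly the unlimited solution.*

*Proof.* On the stencil of a cell, all stage polynomials of the unlimited method lie within $O(h)$ of one value $P$ of $V$. They lie in $K_0$, and their variation is bounded. Hence the truncation, the constraint $G$, relaxation, projection and mixing are inactive.

For the entropy constraint, replace $\eta$ by $\eta(\cdot|P)$ and the entropy flux by $-\eta'(P)\cdot(F-F(P))$. By conservation, this does not change the difference between a stage's quadrature entropy and its budget. Both new functions vanish to second order at $P$, so that difference is $O(h^2)$. It is smaller than $h^{3/2}$ for small $h$. ∎

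Error estimates for the unlimited method, such as those of [22] in the range where they imply an $O(h)$ maximum-norm error, therefore carry over unchanged.

## 9. Conclusions and outlook

For the one-dimensional full Euler system, a cell entropy inequality, a compact state set and a sublogarithmic variation bound together force convergence to piecewise regular solutions with arbitrarily strong waves. The variation bound can always be imposed, conservatively and consistently. In Lagrangian coordinates the state bound can be imposed as well, which gives schemes of any polynomial degree whose convergence is unconditional.

Three questions remain. The first is to pass through the formation of new shocks, for which the shifted front tracking of [4, 5] is a natural tool to combine with Proposition 5.1. The second is to remove the boundedness hypothesis in Eulerian coordinates. The third is to obtain a rate, which would require a quantitative form of Proposition 5.1.

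## References

[1] P. Baiti, A. Bressan, H. K. Jenssen, An instability of the Godunov scheme, *Comm. Pure Appl. Math.* 59 (2006).

[2] S. Bianchini, BV solutions of the semidiscrete upwind scheme, *Arch. Ration. Mech. Anal.* 167 (2003).

[3] J. Cheeger, Quantitative differentiation: a general formulation, *Comm. Pure Appl. Math.* 65 (2012).

[4] G. Chen, C. Faile, S. G. Krupa, Quantitative weak-BV stability of "wild" solutions to compressible Euler equations, with a view towards higher systems, arXiv:2509.16432.

[5] G. Chen, S. G. Krupa, A. F. Vasseur, Uniqueness and weak-BV stability for $2\times2$ conservation laws, arXiv:2010.04761.

[6] G.-Q. Chen, H. Frid, Y. Li, Uniqueness and stability of Riemann solutions with large oscillation in gas dynamics, *Comm. Math. Phys.* 228 (2002).

[7] C. M. Dafermos, The second law of thermodynamics and stability, *Arch. Ration. Mech. Anal.* 70 (1979).

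[8] R. J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, *Indiana Univ. Math. J.* 28 (1979).

[9] R. J. DiPerna, Convergence of approximate solutions to conservation laws, *Arch. Ration. Mech. Anal.* 82 (1983).

[10] B. Engquist, P. Lötstedt, B. Sjögreen, Nonlinear filters for efficient shock computation, *Math. Comp.* 52 (1989).

[11] E. Feireisl, M. Lukáčová-Medviďová, H. Mizerová, Convergence of finite volume schemes for the Euler equations via dissipative measure-valued solutions, *Found. Comput. Math.* 20 (2020).

[12] U. S. Fjordholm, R. Käppeli, S. Mishra, E. Tadmor, Construction of approximate entropy measure valued solutions for hyperbolic systems of conservation laws, *Found. Comput. Math.* 17 (2017).

[13] J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, *Comm. Pure Appl. Math.* 18 (1965).

[14] M.-J. Kang, A. F. Vasseur, Criteria on contractions for entropic discontinuities of systems of conservation laws, *Arch. Ration. Mech. Anal.* 222 (2016).

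[15] S. G. Krupa, Criteria for the a-contraction and stability for the piecewise-smooth solutions to hyperbolic balance laws, arXiv:1904.09475.

[16] S. G. Krupa, Finite time stability for the Riemann problem with extremal shocks for a large class of hyperbolic systems, arXiv:1905.04347.

[17] P. D. Lax, Shock waves and entropy, in *Contributions to Nonlinear Functional Analysis*, Academic Press, 1971.

[18] N. Leger, A. Vasseur, Relative entropy and the stability of shocks and contact discontinuities for systems of conservation laws with non-BV perturbations, *Arch. Ration. Mech. Anal.* 201 (2011).

[19] T.-T. Li, W.-C. Yu, *Boundary Value Problems for Quasilinear Hyperbolic Systems*, Duke University, 1985.

[20] Y. Liu, W. Guo, Y. Jiang, Z. Sun, A limiter-based approach to construct high-order fully-discrete entropy stable explicit DG schemes for hyperbolic conservation laws, arXiv:2603.27478.

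[21] J.-G. Liu, Z. Xin, Nonlinear stability of discrete shocks for systems of conservation laws, *Arch. Ration. Mech. Anal.* 125 (1993).

[22] J. Luo, C.-W. Shu, Q. Zhang, A priori error estimates to smooth solutions of the third order Runge–Kutta discontinuous Galerkin method for symmetrizable systems of conservation laws, *ESAIM Math. Model. Numer. Anal.* 49 (2015).

[23] L. I. Rudin, S. Osher, E. Fatemi, Nonlinear total variation based noise removal algorithms, *Physica D* 60 (1992).

[24] S. Schochet, Sufficient conditions for local existence via Glimm's scheme for large BV data, *J. Differential Equations* 89 (1991).

[25] Z. Sun, Fully discrete multi-entropy-stable compact Runge–Kutta discontinuous Galerkin methods for hyperbolic conservation laws, arXiv:2610.18837.

[26] D. H. Wagner, Equivalence of the Euler and Lagrangian equations of gas dynamics for weak solutions, *J. Differential Equations* 68 (1987).

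[27] K. Wu, EPO: A unified framework for entropy stability, positivity, and oscillation suppression, arXiv:2604.00301.

[28] X. Zhang, C.-W. Shu, On positivity-preserving high order discontinuous Galerkin schemes for compressible Euler equations on rectangular meshes, *J. Comput. Phys.* 229 (2010).
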